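\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\C{\mathbb{C}}
\def\Diff{\mathop{\mathrm{Diff}}\nolimits}
\def\SL{\mathrm{SL}}
\def\supp{\mathop{\mathrm{supp}}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{convention}[theorem]{Convention}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\begin{document}

\title{Flat bundles over surfaces of small genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Milnor and Wood determined which circle bundles over a closed oriented surface
are flat. We solve the same problem for oriented torus bundles. Over a surface
of genus at least two every such bundle is flat, with real analytic holonomy;
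over a torus it is flat exactly when its Euler class is torsion. We also prove
that over a surface of genus at least three, every bundle with compact
connected structure group and closed fiber of dimension at least three is
smoothly flat. This extends a theorem of Mann from topological to smooth flat
structures, and from Seifert fibered $3$-manifolds to arbitrary circle actions.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Milnor \cite{Mi} and Wood \cite{Wo} showed that an oriented circle bundle over
the closed oriented surface $\Sigma_h$ of genus $h\ge1$ is flat if and only if
its Euler number $e$ satisfies $|e|\le 2h-2$. We give the corresponding
classification for bundles with fiber the torus $T^2=\R^2/\Z^2$, and show that
no inequality of this kind holds for a circle action on a closed manifold of
dimension at least three.

A smooth bundle over $\Sigma_h$ with fiber $M$ is \emph{flat} if it is
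isomorphic to $(\widetilde\Sigma_h\times M)/\pi_1\Sigma_h$ for some action of
$\pi_1\Sigma_h$ on $M$ by diffeomorphisms, called the \emph{holonomy}. If
homeomorphisms are allowed, the bundle is \emph{topologically flat}. It is a
well known problem to decide which surface bundles over surfaces are flat; see
\cite{KM}, \cite{BCS}. Our first theorem settles the case of fibers of genus
one. An oriented torus bundle is determined by its monodromy
$\rho\colon\pi_1\Sigma_h\to\SL_2(\Z)$ and its Euler class
$e\in H^2(\Sigma_h;\Z^2_\rho)$ (see section~\ref{s:crit}).

\begin{theorem}\label{th:torus}
Let $E$ be an oriented torus bundle over $\Sigma_h$, where $h\ge 1$.
\begin{enumerate}
\item If $h\ge2$, then $E$ has a flat structure with real analytic holonomy.
\item If $e$ is torsion, then $E$ has a flat structure with affine holonomy.
If $e$ is not torsion, then no topological flat structure on $E$ has holonomy
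preserving a probability measure.
\item If $h=1$, then $E$ is flat, smoothly or topologically, if and only if
$e$ is torsion.
\end{enumerate}
\end{theorem}

Over the sphere only the trivial bundle is flat, so the classification is
complete. The new assertion is (1). Assertions (2) and (3) follow from standard
arguments, and are included because they show that the bound $h\ge2$ is sharp.

Mann \cite{Ma} proved that for Seifert fibered $3$-manifolds the Euler class
associated with the rotation of the fibers is unbounded. She constructed
topologically flat bundles over $\Sigma_3$ on which it takes arbitrary values.
Our second theorem provides smooth flat structures over the same base, with no
restriction on the action and in all dimensions from three on.

\begin{theorem}\label{th:compact}
Let a compact connected Lie group $K$ act smoothly on a closed connected
manifold $M$ of dimension at least $3$. Then every bundle over $\Sigma_h$,
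$h\ge3$, with fiber $M$ and structure group $K$ is flat. If $K$ is a circle
acting freely, then the same is true for $h=2$.
\end{theorem}

Let $\Diff_0(M)$ be the identity component of the diffeomorphism group of $M$.
Bundles over $\Sigma_h$ with this structure group are classified by an
invariant in $\pi_1\Diff_0(M)$. Consequently a homomorphism
$\chi\colon\pi_1\Diff_0(M)\to\R$ determines an \emph{Euler class}
$e_\chi\in H^2(\Diff_0(M)^\delta;\R)$, where $\delta$ indicates the discrete
topology.

\begin{corollary}\label{cor}
Let $M$ be $T^2$ or a closed connected manifold of dimension at least $3$. If
$\chi$ is non-zero on the loop defined by some smooth circle action, then
$e_\chi$ is not a bounded cohomology class.
\end{corollary}

\begin{remark}
The first result in this direction is due to Calegari \cite{Ca}, who showed
that the Euler class of flat bundles with fiber $\R^2$ is unbounded; there the
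non-compactness of the fiber is essential. Monod and Nariman \cite{MN} proved
unboundedness for flat $S^3$-bundles, a problem in cohomological degree four
which we do not consider.

As we recall below, flatness over $\Sigma_h$ is a bound on a commutator length
in the universal cover of $\Diff_0(M)$. For the group $\Diff_0(M)$ itself,
Burago, Ivanov and Polterovich \cite{BIP} and Tsuboi \cite{Ts} obtained uniform
bounds on commutator length in dimensions other than two and four. Such bounds
rest on Thurston's perfectness theorem, and they fail for $T^2$ by a theorem of
Bowden, Hensel and Webb \cite{BHW}. Our commutators are explicit, and
dimensions two and four cause no additional difficulty.
\end{remark}

\begin{remark}
We do not settle the flatness problem for surface bundles with fiber of genus
at least two. Nor do we know whether Theorem~\ref{th:compact} holds for $h=2$
in general, or whether it holds when $M$ is the Klein bottle.
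\end{remark}

The reduction to commutators is Milnor's \cite{Mi}. The fact that small
rotations of the circle are commutators of projective transformations is
classical; see \cite{Wo}, \cite{EHN}. Rotations through an angle which varies
from orbit to orbit are also used in \cite{Ca} and \cite{Ma}. We add two
observations. First, conjugating the projective action by a shear of arbitrary
\emph{real} slope produces diffeomorphisms which still descend to the torus.
Second, the equation $u\circ g-u=w$ is easy to solve if the diffeomorphism $g$
is treated as an unknown along with the function $u$.

\section{Outline}

In section~\ref{s:crit} we recall how flatness is expressed in terms of
commutators. In section~\ref{s:trans} we show that, for a certain small number
$\vartheta\ne0$, every translation of $\R^2$ by a vector $(\vartheta,k)$ is a
single commutator of lifts of analytic diffeomorphisms of $T^2$. Thus one
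handle of the base produces an arbitrary Euler number, at the cost of a small
error in the other direction. In section~\ref{s:torus} we cancel the error by
means of a second handle, and prove Theorem~\ref{th:torus}.

In section~\ref{s:var} we show that a variable rotation is a single commutator
whenever some invariant function has no critical points on its support. An
invariant Morse function then reduces Theorem~\ref{th:compact} to a problem
near finitely many orbits. We solve it in section~\ref{s:actions}; for
exceptional orbits we use the construction of section~\ref{s:trans} with a
parameter.

\section{Flat bundles and commutators}\label{s:crit}

\begin{convention}
We write $[a,b]=aba^{-1}b^{-1}$ and $\pi=\pi_1\Sigma_h$. A \emph{standard
system of generators} is a system $a_1,b_1,\dots,a_h,b_h$ coming from a
presentation of $\Sigma_h$ as an oriented $4h$-gon, so that
$\prod[a_i,b_i]=1$. The translation of $\R^2$ by a vector $v$ is denoted by
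$T_v$.
\end{convention}

\subsection{Connected structure groups}

Let $G=\Diff_0(M)$. Its universal cover $\widetilde G$ consists of homotopy
classes of paths starting at the identity, multiplied pointwise, and $\pi_1G$
is a central subgroup of $\widetilde G$. A principal $G$-bundle over $\Sigma_h$
is trivial over the $1$-skeleton, and is classified by its clutching class
$z\in\pi_1G$.

\begin{lemma}[Milnor \cite{Mi}]\label{l:milnor}
If $z$ is a product of at most $h$ commutators in $\widetilde G$, then the
corresponding bundle over $\Sigma_h$ is flat.
\end{lemma}

Indeed, if $z=\prod[A_i,B_i]$, then the images of $A_i,B_i$ in $G$ define a
homomorphism $\pi\to G$, and the resulting flat bundle has clutching class $z$,
up to a universal sign. The sign is immaterial, since the inverse of a product
of $h$ commutators is again such a product.

\subsection{Torus bundles}

Let $\widehat G$ be the group of orientation preserving homeomorphisms $F$ of
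$\R^2$ for which there is a matrix $L(F)\in\SL_2(\Z)$ such that
\[
F(p+v)=F(p)+L(F)v\qquad\text{for all } p\in\R^2,\ v\in\Z^2 .
\]
These are the lifts of orientation preserving homeomorphisms of $T^2$, and two
lifts of the same homeomorphism differ by an integral translation.

Let $E$ be an oriented torus bundle over $\Sigma_h$, $h\ge1$, with monodromy
$\rho$. Let $I\subset\Z^2$ be the subgroup generated by the vectors
$\rho(\gamma)v-v$, and let $I_\R\subset\R^2$ be its linear span. By Poincar\'e
duality $H^2(\Sigma_h;\Z^2_\rho)=\Z^2/I$. The Euler class $e$ is the class of
the extension
\[
1\longrightarrow\Z^2\longrightarrow\pi_1E\longrightarrow\pi\longrightarrow1 .
\]
It is represented by the vector $\prod[\hat a_i,\hat b_i]\in\Z^2$, where
$\hat a_i,\hat b_i\in\pi_1E$ are any lifts of a standard system of generators.
In particular, $e$ is torsion if and only if this vector belongs to $I_\R$. By
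the Earle--Eells theorem \cite{EE}, the affine group $T^2\rtimes\SL_2(\Z)$ is
homotopy equivalent to the group of orientation preserving diffeomorphisms of
$T^2$. Hence the pair $(\rho,e)$ determines $E$ up to smooth isomorphism; see
also \cite[\S4]{Wal}.

\begin{lemma}\label{l:crit}
Suppose that $A_i,B_i\in\widehat G$ are diffeomorphisms such that
\begin{equation}\label{eq:crit}
L(A_i)=\rho(a_i),\qquad L(B_i)=\rho(b_i),\qquad
\prod_{i=1}^h[A_i,B_i]=T_v ,
\end{equation}
where $v\in\Z^2$ represents $e$. Then $E$ has a flat structure whose holonomy
is induced by $A_i,B_i$. Conversely, lifts of the holonomy of any topological
flat structure on $E$ satisfy \eqref{eq:crit} for some representative $v$ of
$e$.
\end{lemma}

\begin{proof}
The fundamental group of the flat bundle with holonomy $\varphi$ is its group
of deck transformations on $\widetilde\Sigma_h\times\R^2$. This is the group of
pairs $(\gamma,F)\in\pi\times\widehat G$ such that $F$ lifts $\varphi(\gamma)$.
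Hence the monodromy is given by $L$, and the Euler class is represented by the
product of the commutators of the lifts. Both assertions follow.
\end{proof}

\section{Translations as commutators}\label{s:trans}

Identify $\R P^1$ with $\R/\Z$ so that rotations act by translations. The
universal cover $P$ of $\mathrm{PSL}_2(\R)$ then acts on $\R$ by analytic
diffeomorphisms commuting with $x\mapsto x+1$. It contains all translations of
$\R$, and it is diffeomorphic to $\R^3$. We need the classical commutator
formula in a form which depends smoothly on a parameter.

\begin{lemma}\label{l:psl}
For some $\tau_0>0$ there are smooth paths $\alpha_\tau,\beta_\tau\in P$,
$\tau\in[0,\tau_0]$, starting at the identity, such that
$[\alpha_\tau,\beta_\tau]$ is the translation by a number $\vartheta(\tau)$.
The function $\vartheta$ is smooth, and $\vartheta(\tau)\neq0$ for $\tau>0$.
\end{lemma}

\begin{proof}
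In the Lie algebra of $P$ put
\[
X=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad
Y=\begin{pmatrix}0&1\\1&0\end{pmatrix},\qquad
J=\begin{pmatrix}0&1\\-1&0\end{pmatrix}.
\]
The element $J$ generates the translations, and $XY-YX=2J$. By the
Baker--Campbell--Hausdorff formula, for small $\tau$ we have
\[
[\exp\tau X,\exp\tau Y]=\exp(\tau^2Z(\tau)),
\]
where $Z$ is smooth and $Z(0)=2J$. The image of $\mathrm{ad}\,J$ is spanned by
$X$ and $Y$. Therefore the map $(c,t)\mapsto t\,\mathrm{Ad}_cJ$, defined on
$P\times\R$, is a submersion at $(1,2)$. Consequently
$Z(\tau)=t(\tau)\mathrm{Ad}_{c(\tau)}J$ for smooth paths $c$ and $t$ with
$c(0)=1$ and $t(0)=2$. Put
\[
\alpha_\tau=c(\tau)^{-1}\exp(\tau X)c(\tau),\qquad
\beta_\tau=c(\tau)^{-1}\exp(\tau Y)c(\tau).
\]
Their commutator is $\exp(\tau^2t(\tau)J)$, as required.
\end{proof}

\begin{convention}
From now on $\alpha=\alpha_{\tau_0}$, $\beta=\beta_{\tau_0}$ and
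$\vartheta_0=\vartheta(\tau_0)$.
\end{convention}

For $\kappa\in\R$ and $g\in P$, define an analytic diffeomorphism of $\R^2$ by
\begin{equation}\label{eq:shear}
\Phi_\kappa(g)(x,y)=\bigl(g(x),\;y+\kappa\,(g(x)-x)\bigr).
\end{equation}

\begin{lemma}\label{l:shear}
For every real $\kappa$, the map $\Phi_\kappa$ is a homomorphism from $P$ to
the kernel of $L\colon\widehat G\to\SL_2(\Z)$. For every real $k$,
\[
[\Phi_{k/\vartheta_0}(\alpha),\Phi_{k/\vartheta_0}(\beta)]=T_{(\vartheta_0,k)} .
\]
\end{lemma}

\begin{proof}
The map $\Phi_\kappa(g)$ is the conjugate of $g\times\mathrm{id}$ by the shear
$(x,y)\mapsto(x,y+\kappa x)$. Hence $\Phi_\kappa$ is a homomorphism. Although
the shear need not preserve $\Z^2$, the function $g(x)-x$ has period one, and
so $\Phi_\kappa(g)$ commutes with all integral translations. Finally,
$\Phi_\kappa$ takes the translation by $\vartheta_0$ to
$T_{(\vartheta_0,\kappa\vartheta_0)}$.
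\end{proof}

\begin{example}\label{ex:principal}
For every integer $k$ we have
\[
[\Phi_0(\beta),\Phi_0(\alpha)]\cdot
[\Phi_{k/\vartheta_0}(\alpha),\Phi_{k/\vartheta_0}(\beta)]
=T_{(-\vartheta_0,0)}T_{(\vartheta_0,k)}=T_{(0,k)} .
\]
Thus the product of a circle and any oriented circle bundle over $\Sigma_2$ is
a flat torus bundle. For $|k|>2$ the circle bundle itself is not flat.
\end{example}

\section{Flat torus bundles}\label{s:torus}

In this section we prove Theorem~\ref{th:torus}. Let $v=(v_1,v_2)\in\Z^2$
represent the Euler class of $E$.

\subsection{Torsion Euler classes}

\begin{lemma}\label{l:affine}
Let $A_i,B_i$ range over the affine maps of $\R^2$ with linear parts
$\rho(a_i),\rho(b_i)$. Then $\prod[A_i,B_i]$ ranges over the translations by
all vectors of $I_\R$.
\end{lemma}

\begin{proof}
The product is a translation, and its vector is a linear function of the
translation parts of $A_i,B_i$. This function is the cellular coboundary
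\[
C^1(\Sigma_h;\R^2_\rho)\longrightarrow C^2(\Sigma_h;\R^2_\rho)=\R^2 .
\]
Its image is contained in $I_\R$, because all $A_i,B_i$ act on $\R^2/I_\R$ by
translations. Its cokernel $H^2(\Sigma_h;\R^2_\rho)$ has the dimension of
$\R^2/I_\R$ by Poincar\'e duality. Hence the image is $I_\R$.
\end{proof}

If $e$ is torsion, then $v\in I_\R$. By Lemmas~\ref{l:affine} and \ref{l:crit},
the bundle $E$ has a flat structure with affine holonomy.

Conversely, suppose that the holonomy of a topological flat structure on $E$
preserves a probability measure $\nu$. For $F\in\widehat G$ the function
$F(p)-L(F)p$ is periodic, so the mean displacement
\[
m(F)=\int_{T^2}\bigl(F(p)-L(F)p\bigr)\,d\nu(p)
\]
is defined. If $F'$ induces a map preserving $\nu$, then
$m(FF')=m(F)+L(F)m(F')$. Therefore $F\mapsto T_{m(F)}\circ L(F)$ is a
homomorphism from the group of lifts of the holonomy to the affine group. It
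preserves linear parts and fixes each integral translation. Applying it to
\eqref{eq:crit}, we conclude from Lemma~\ref{l:affine} that $v\in I_\R$. This
proves assertion (2).

Assertion (3) follows from (2), since every action of the amenable group $\Z^2$
on a compact space preserves a probability measure.

\subsection{Euler classes of infinite order}

It remains to prove assertion (1) when $e$ is not torsion. In this case
$I_\R\neq\R^2$, and there are two possibilities.

If $I_\R=0$, then $\rho$ is trivial. We choose an oriented basis of $\Z^2$ in
which $v=(0,k)$. We use Example~\ref{ex:principal} on the first two handles and
the identity maps on the others.

Otherwise $I_\R$ is a rational line, and we choose an oriented basis of $\Z^2$
in which $I_\R=\R\times 0$. Each matrix $\rho(\gamma)$ preserves the coordinate
$y$ and has determinant one. Hence
\[
\rho(\gamma)(x,y)=(x+n(\gamma)y,\;y)
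\]
for a non-zero homomorphism $n\colon\pi\to\Z$. The class
$n\in H^1(\Sigma_h;\Z)$ is a multiple of the Poincar\'e dual of a
non-separating simple closed curve. Consequently there is a standard system of
generators such that $N=n(a_1)$ is non-zero and $n$ vanishes on all the other
generators. Put
\[
A_1(x,y)=(x+Ny,\,y),\qquad B_1=T_{(0,\,(v_1-\vartheta_0)/N)},
\]
\[
A_2=\Phi_{v_2/\vartheta_0}(\alpha),\qquad B_2=\Phi_{v_2/\vartheta_0}(\beta),
\]
and let the remaining $A_i,B_i$ be the identity. These maps are analytic and
have the required linear parts, and
\[
[A_1,B_1]\,[A_2,B_2]=T_{(v_1-\vartheta_0,\,0)}\,T_{(\vartheta_0,\,v_2)}=T_v .
\]
In view of Lemma~\ref{l:crit}, this completes the proof of
Theorem~\ref{th:torus}.

\section{Variable rotations}\label{s:var}

Let $M$ be a closed manifold, $G=\Diff_0(M)$, and $U\subset M$ an open subset.
We say that an element of $\widetilde G$ is \emph{supported in $U$} if it is
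represented by a path of diffeomorphisms supported in a compact subset of $U$.
A \emph{commutator in $U$} is a commutator of two such elements. Elements
supported in disjoint sets commute. Hence if $U_1,\dots,U_l$ are disjoint and
$c_j$ is a commutator in $U_j$, then $c_1\cdots c_l$ is a single commutator.

\begin{definition}
Let $\theta$ be a smooth action of $S^1=\R/\Z$ on $U$, and let $w$ be an
invariant smooth real function with compact support in $U$. The \emph{variable
rotation} $\theta_w$ is the diffeomorphism $p\mapsto\theta_{w(p)}(p)$, extended
to $M$ by the identity. The class in $\widetilde G$ of the path
$t\mapsto\theta_{tw}$, $t\in[0,1]$, is denoted by $\tilde\theta_w$.
\end{definition}

Since $w$ is constant on orbits, we have
$\tilde\theta_{w+w'}=\tilde\theta_w\tilde\theta_{w'}$. If $U=M$, then
$\tilde\theta_1\in\pi_1G$ is the loop defined by the action.

\begin{lemma}\label{l:one}
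Suppose that some invariant smooth function $f$ on $U$ has no critical points
on $\supp w$. Then $\tilde\theta_w$ is a commutator in $U$.
\end{lemma}

\begin{proof}
Choose an invariant neighborhood $O$ of $\supp w$ whose closure in $U$ is
compact and contains no critical points of $f$. Using an invariant metric and
an invariant cut-off function, we obtain an invariant vector field $\xi$ with
compact support in $U$ such that $df(\xi)=1$ on $O$. Let $\phi_s$ be its flow,
and put
\[
g(p)=\phi_{\varepsilon w(p)}(p).
\]
For all small $\varepsilon>0$ this map is $C^1$-close to the identity, and is
therefore a diffeomorphism. Letting $\varepsilon$ decrease to zero, we obtain a
lift $\tilde g\in\widetilde G$ supported in $U$. We fix $\varepsilon$ so small
that the flow segment from $p$ to $g(p)$ lies in $O$ for every $p\in\supp w$.
Then $f\circ g-f=\varepsilon w$.

Let $u$ be an invariant function with compact support in $U$ which equals
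$f/\varepsilon$ on $O$. Since $g$ is the identity outside $\supp w$, we have
\[
u\circ g-u=w
\]
everywhere. The map $g$ commutes with the action, and so
$g^{-1}\theta_{tu}g=\theta_{t(u\circ g)}$ for all $t$. Conjugation by
$\tilde g$ in $\widetilde G$ is given by conjugation of paths by $g$. Hence
\[
[\tilde g^{-1},\tilde\theta_u]
=\tilde\theta_{u\circ g}\,\tilde\theta_{-u}=\tilde\theta_w. \qedhere
\]
\end{proof}

\begin{remark}
The lemma imposes no bound on $w$. A large function $w$ is compensated by a
small displacement $g$ and a large function $u$.
\end{remark}

\section{Circle actions}\label{s:actions}

\begin{theorem}\label{th:circle}
Let $\theta$ be a smooth circle action on a closed connected manifold $M$ of
dimension at least $3$. Then $\tilde\theta_1$ is a product of three commutators
in $\widetilde G$. If the action is free, it is a product of two.
\end{theorem}

We will use two standard facts. By Wasserman's theorem \cite{Wa}, there is an
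invariant smooth function $f$ on $M$ with finitely many critical orbits. By the
slice theorem, these orbits have disjoint invariant neighborhoods
$U_1,\dots,U_l$, each of the form $S^1\times_HV$. Here $H$ is the isotropy
group of the orbit and $V$ is an orthogonal representation of $H$. We denote
the function $|v|^2$ on such a neighborhood by $r$.

Let $w_j$ be a compactly supported smooth function of $r$ on $U_j$ which equals
one near the central orbit, and put $w_0=1-\sum w_j$. Then
\begin{equation}\label{eq:split}
\tilde\theta_1=\tilde\theta_{w_0}\cdot\tilde\theta_{w_1}\cdots\tilde\theta_{w_l}.
\end{equation}
The function $f$ has no critical points on $\supp w_0$, so the first factor is
a commutator by Lemma~\ref{l:one}. The sets $U_j$ are disjoint. Thus
Theorem~\ref{th:circle} follows from the next three lemmas, in which we write
$U=U_j$ and $w=w_j$. For a free action only the first of them is needed.

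\begin{lemma}
If $V$ contains a non-zero $H$-invariant vector, then $\tilde\theta_w$ is a
commutator in $U$.
\end{lemma}

\begin{proof}
The scalar product with this vector is an invariant function on $U$ without
critical points, and Lemma~\ref{l:one} applies.
\end{proof}

\begin{lemma}
If $H=S^1$ and $V$ contains no non-zero invariant vector, then
$\tilde\theta_w$ is a product of two commutators in $U$.
\end{lemma}

\begin{proof}
We have $U=V=\C^d$ with a diagonal action, and $d\ge2$ because $\dim M\ge3$.
Write $\theta_s=\theta'_s\theta''_s$, where $\theta'$ rotates only the first
coordinate and $\theta''$ rotates only the others. Both actions preserve $r$,
and $\tilde\theta_w=\tilde\theta'_w\tilde\theta''_w$. We apply
Lemma~\ref{l:one} to $\theta'$ with the function $\mathrm{Re}\,z_2$, and to
$\theta''$ with the function $\mathrm{Re}\,z_1$.
\end{proof}

\begin{lemma}
If $H$ is finite and $V$ contains no non-zero invariant vector, then
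$\tilde\theta_w$ is a product of two commutators in $U$.
\end{lemma}

\begin{proof}
Let $q$ be the order of $H$. Then $U$ is the quotient of $\R\times V$ by
$(t,v)\sim(t+1,Av)$, where $A$ is orthogonal and $A^q=1$, and the action is
$\theta_s(t,v)=(t+qs,v)$. The map $A$ has no eigenvalue $1$, and
$\dim V=\dim M-1\ge2$. Therefore it has either a pair of non-real eigenvalues
or a repeated eigenvalue $-1$. In both cases there is an orthogonal splitting
\[
V=\C\oplus V',\qquad A=e^{2\pi ia/q}\oplus A',
\]
where $a$ is an integer. Multiplying the complex coordinate by
$e^{-2\pi iat/q}$, we obtain coordinates $(t,z,v')$ in which the identification
and the action are
\[
(t,z,v')\sim(t+1,z,A'v'),\qquad
\theta_s(t,z,v')=(t+qs,\;e^{-2\pi ias}z,\;v').
\]
Thus $\theta_s=\mu_s\lambda_s$ for the commuting circle actions
\[
\lambda_s(t,z,v')=(t+qs,z,v'),\qquad
\mu_s(t,z,v')=(t,e^{-2\pi ias}z,v').
\]
Both preserve $r=|z|^2+|v'|^2$. The function $\mathrm{Re}\,z$ is
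$\lambda$-invariant and has no critical points. By Lemma~\ref{l:one}, the
element $\tilde\lambda_{w'}$ is a commutator in $U$ for every compactly
supported function $w'$ of $r$. Since
\[
\tilde\theta_w=\bigl(\tilde\mu_w\tilde\lambda_{w''}\bigr)\,\tilde\lambda_{w-w''},
\]
it suffices to find one compactly supported function $w''$ of $r$ for which
$\tilde\mu_w\tilde\lambda_{w''}$ is a commutator in $U$.

Choose $R$ so that $w$ is supported in $\{r<R\}$. Let $\mathcal P$ be the group
of smooth maps $r\mapsto g_r$ from $[0,\infty)$ to $P$ which equal the identity
for $r\ge R$. It is contractible, since $P$ is diffeomorphic to $\R^3$. Put
$\kappa(r)=-a\,w(r)/\vartheta_0$ and, in analogy with \eqref{eq:shear},
\[
\Phi(g)(t,z,v')=\bigl(g_r(t),\;e^{2\pi i\kappa(r)(g_r(t)-t)}z,\;v'\bigr).
\]
The function $g_r(t)-t$ has period one in $t$, so $\Phi(g)$ descends to $U$. It
preserves $r$, and it is the identity for $r\geq R$. The identity
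\[
g_r(g'_r(t))-t=\bigl(g_r(g'_r(t))-g'_r(t)\bigr)+\bigl(g'_r(t)-t\bigr)
\]
shows that $\Phi$ is a homomorphism $\mathcal P\to G$. As $\mathcal P$ is
contractible, $\Phi$ lifts to a homomorphism
$\widetilde\Phi\colon\mathcal P\to\widetilde G$, whose values are supported in
$U$.

Let $\tau\colon[0,\infty)\to[0,\tau_0]$ be a smooth function which equals
$\tau_0$ on $\supp w$ and vanishes for $r\ge R$. By Lemma~\ref{l:psl}, the
commutator of the elements $r\mapsto\alpha_{\tau(r)}$ and
$r\mapsto\beta_{\tau(r)}$ of $\mathcal P$ is the translation by the function
$\vartheta(\tau(r))$. This element is joined to the identity by the
translations by $s\vartheta(\tau(r))$, $s\in[0,1]$. Put
$w''=\vartheta(\tau(r))/q$. Since $\kappa(r)\vartheta(\tau(r))=-a\,w(r)$ for
all $r$, the image of this path under $\Phi$ is
$s\mapsto\mu_{sw}\lambda_{sw''}$. Consequently
\[
\tilde\mu_w\tilde\lambda_{w''}
=\bigl[\widetilde\Phi(\alpha_{\tau(\cdot)}),\;
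\widetilde\Phi(\beta_{\tau(\cdot)})\bigr],
\]
which is a commutator in $U$.
\end{proof}

This completes the proof of Theorem~\ref{th:circle}.

\begin{proof}[Proof of Theorem~\ref{th:compact}]
The clutching class of the bundle is the image of an element of $\pi_1K$. The
fundamental group of a maximal torus maps onto $\pi_1K$, so this element is
represented by a homomorphism $S^1\to K$. Hence the clutching class is
$\tilde\theta_1$ for a smooth circle action $\theta$ on $M$. The first
assertion follows from Theorem~\ref{th:circle} and Lemma~\ref{l:milnor}.

Suppose that $K$ is a circle acting freely by $\theta$. The clutching class is
then $\tilde\theta_k$ for a constant integer $k$. We multiply all the functions
in \eqref{eq:split} by $k$. Lemma~\ref{l:one} applies to each factor as before,
and so $\tilde\theta_k$ is a product of two commutators.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
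Let $z$ be the loop of a circle action with $\chi(z)\ne0$. By
Theorem~\ref{th:compact}, or by Example~\ref{ex:principal} and a change of
basis if $M=T^2$, the bundle over $\Sigma_3$ with clutching class $z^k$ has a
flat structure with holonomy in $\Diff_0(M)$ for every integer $k$. The class
$e_\chi$ takes the value $k\chi(z)$ on this bundle. On the other hand, a
bounded class takes a bounded set of values on flat bundles over a fixed closed
surface.
\end{proof}

\end{document}
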